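\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\sh}{\mathsf h}
\newcommand{\sv}{\mathsf v}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\pair}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
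\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[$2$-class groups of pure fields]{On the Distribution of $2$-Class Groups of Pure Fields of $2$-Power Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n$ be a squarefree integer with $r$ odd prime factors. The distribution of the $2$-class group of $\Q(\sqrt n)$ was found by Smith. We find it for the pure quartic field $\Q(\sqrt[4]{n})$, and jointly for the fields $\Q(\sqrt[2^j]{n})$. In particular, the $2$-adic valuation of the class number of $\Q(\sqrt[2^j]{n})$, minus $jr$, has a limiting distribution. The law comes from random Hermitian matrices over a noncommutative ring. All results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}
Let $n>1$ be a squarefree integer with $r=r(n)$ odd prime factors. For $j\geq 1$ put $K_j=\Q(\sqrt[2^j]{n})$, and let $A_j$ be the $2$-primary part of the class group of $K_j$. We ask how $A_j$ is distributed as $n$ varies. The first open case is the pure quartic field $K_2$. Here is what was known.
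\begin{enumerate}
\item[(i)] If $n$ is prime, then $A_2$ is cyclic (Parry \cite{Parry}). Continuing work of Parry and Lemmermeyer \cite{Monsky}, Li and Xu \cite{LX} found all primes with $|A_2|\leq 2$, and deduced a density for $|A_2|=4$ among $n\equiv-1\bmod 16$ from a conjectural relation with $\Q(\sqrt{-2n})$. For $j>2$ see \cite{LOXZ}.
\item[(ii)] For $j=1$, the $2$-rank is given by genus theory, and Gerth \cite{Gerth} predicted the distribution of $2A_1$. Fouvry and Kl\"uners \cite{FK} proved this for the $4$-rank and Smith \cite{Smith} proved it in full. Cyclic fields of odd prime degree are treated in \cite{KP,Smith}.
\item[(iii)] For abelian fields of prime power degree there are rank formulas valid for almost all fields \cite{KL}. For pure quartic fields there are statistics of the genus number \cite{DP}.
\end{enumerate}
Smith's general theory allows twists of prime power order, but we know of no theorem or conjecture on the distribution of $A_j$ for $j\geq2$. Our first result shows that a distribution exists. Write $\rk_{2^a}A=\dim_{\F_2}2^{a-1}A/2^aA$, and put
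\[ d_{j,a}(n)=\begin{cases}\rk_{2^a}A_j-r,& 1\leq a\leq j,\\ \rk_{2^a}A_j,& a>j.\end{cases}\]

\begin{thm}\label{thm:law}
Fix $j_0\geq1$. Each value of the family $(d_{j,a}(n))_{j\leq j_0,\,a\geq1}$ is taken on a set of squarefree integers $n$ which has a relative natural density, and these densities sum to $1$. In particular, $\ord_2(h_{K_j})-j\,r(n)$ has a limiting distribution for every $j$.
\end{thm}

Thus $A_j$ is $(\Z/2^j)^r$ up to an error which is bounded in probability. The law is determined by its moments, which are the finite sums \eqref{eq:main}. They are simplest for the quotient $A_j'$ of $A_j$ by the classes of the primes dividing $2n$, and we state that case here.

Let $G$ be the group of maps $t\mapsto ut+a$ with $u\in\Z_2^\times$ and $a\in\Z_2$, and let $\chi$ send such a map to $u$. Write $x$ for $t\mapsto t+1$ and $[u]$ for $t\mapsto ut$. Let $I$ be the augmentation ideal of $\Lambda=\Z_2[[G]]$, and put $\omega=x-1$. Since $\Lambda\omega=\omega\Lambda$, we may invert $\omega$. Let $R$ be the subring of $\Lambda[\omega^{-1}]$ generated by $I\omega^{-1}$. It is stable under the involution $g^*=\chi(g)g^{-1}$, it contains the idempotent $e=([-1]-1)\omega^{-1}$, and it acts on the augmentation ideal $V_j$ of $\Z_2[x]/(x^{2^j}-1)$; see \S2. For a finite $R$-module $M$, let $\Alt(M)$ be the group of alternating pairings $\Omega:M\times M\to\Q/\Z$ with $\Omega(au,u')=\Omega(u,a^*u')$ for all $a\in R$.

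\begin{thm}\label{thm:moments}
Let $B_1,\dots,B_{j_0}$ be finite abelian $2$-groups. The mean value of $\prod_j|\Hom(A_j',B_j)|$ over the squarefree integers $n\not\equiv\pm1\bmod 8$ is
\[ \sum_{M}\frac{|\Alt(M)|}{|(1-e)M|},\]
where $M$ runs over the $R$-submodules of $\bigoplus_j V_j\otimes B_j$.
\end{thm}

For $j_0=1$ we have $eM=0$ and $\Alt(M)=0$, and we recover the moments of Gerth's law. For $j_0\geq2$ there are nonzero alternating pairings, because $V_j$ and its Tate dual have common subquotients. A similar factor occurs in the heuristics for base fields with roots of unity \cite{LST}.

These moments come from a random matrix. Let $\widehat R$ be the profinite completion of $R$ defined in \S2. Take a Haar random $d\times d$ matrix $Y$ and an independent Haar random row vector $\xi$ over $\widehat R$. Write $Y^\dagger$ for the conjugate transpose, and put
\[ \cK(M)=\{b\in M^d:\ (Y+Y^\dagger)b=0,\ (1-e)\xi b=0\}.\]
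Let $\mathsf A_j$ be the Pontryagin dual of $\cK(V_j\otimes\Q_2/\Z_2)$.

\begin{thm}\label{thm:model}
The limiting distribution of $(A'_j)_{j\leq j_0}$ over the squarefree integers $n\not\equiv\pm1\bmod8$ exists, and equals the limit as $d\to\infty$ of the distribution of $(\mathsf A_j)_{j\leq j_0}$.
\end{thm}

For pure quartic fields this gives, for example, the following densities.

\begin{cor}\label{cor:quartic}
Put $\eta=\prod_{i\geq1}(1-2^{-i})=0.2887\ldots$. Among the squarefree integers $n\not\equiv\pm1\bmod 8$, those with $A_1'=0$ and $A_2'\cong\Z/2^i$ have density $\eta$ if $i=0$, and $3\eta/4^i$ if $i\geq1$.
\end{cor}

Our method needs $n$ to have many prime factors. It says nothing about prime $n$, and in particular nothing about Milovic's conjecture \cite{Milovic}, which is discussed in \cite{LX}.

The proof rests on Smith's idea that, as several prime factors of $n$ vary, the highest multilinear term of a class group invariant is governed by a Frobenius element. We do not use his theorems. We reach this term through Fox calculus on Koch's presentation, as in Morishita's theory of Milnor invariants \cite{Morishita}, and we compute moments in the manner of \cite{HB,FK}. The main new step deals with self-duality. We choose the presentation so that the product of the local relators is exactly $1$, by analogy with the Artin presentations of $3$-manifold groups \cite{Win}. The moments then become Gauss sums of a Hermitian form, and only Lagrangian submodules contribute to their mean.

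The sections are arranged in this order. In \S2 we study $R$, and in \S3 we construct the Hermitian form. The estimates for primes are in \S4 and the Gauss sums are evaluated in \S5. The results above are deduced in \S6.

\section{Preliminary on the ring $R$}
Let $\fm$ be the maximal ideal of $\Lambda$, and put
\[c=[-1],\quad \gamma=[5],\quad J=\Lambda\omega,\quad \cD=I\omega^{-1},\quad \delta(g)=(g-1)\omega^{-1},\quad \theta=\omega\omega^*=-\omega-\omega^*.\]
Then $\cD=\Lambda+\Lambda e+\Lambda\delta(\gamma)$ is a $\Lambda$-bimodule, and $I^*$ is the kernel of $\chi:\Lambda\to\Z_2$. For $k\in\Z$ we have $J^k/J^{k+1}=\Z_2[[\Z_2^\times]]\,\omega^k$, and in this quotient
\begin{equation}\label{eq:graded}
\omega^k[u]=u^{-k}[u]\omega^k,\qquad ([u]\omega^k)^*=(-1)^ku^{k+1}[u^{-1}]\omega^k.
\end{equation}

\begin{lem}\label{lem:ring}
$(1)$ We have $\cD^*=\cD$, $\omega\cD=I^*$, $\cD\omega+\omega\cD=\fm$ and $\fm\cD=\cD\fm$.

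$(2)$ If $\chi(g)=-1$, then $\delta=\delta(g)$ satisfies $\delta^*=1-\delta$, $\delta g=\delta+g-1$ and $\delta^2=\delta$.

$(3)$ We have $\delta(\gamma)^*\equiv\delta(\gamma)\bmod\fm\cD$.
\end{lem}

\begin{proof}
The first two claims of (1) follow from \eqref{eq:graded} with $k=-1$. The others follow from $I+I^*=\fm$ and $\fm I=2I+I^2=I\fm$. For (2), use $g^2=1$ and $g\omega^{-1}g=(\omega^*)^{-1}=-1-\omega^{-1}$. For (3), note that $\delta(\gamma)^*=-x(u\gamma^{-1}-1)\omega^{-1}$ with $u=5(x^{1/5}-1)/\omega\equiv1\bmod\fm\omega$.
\end{proof}

By a \emph{module} we mean a finite left $R$-module, continuous for $\Lambda$, whose composition factors have order $2$ and are killed by $\delta(\gamma)$. There are two simple modules, $\F^+$ with $e=0$ and $\F^-$ with $e=1$. If $M$ is a module, then $\fm M$ is a submodule. The dual $M^*=\Hom(M,\Q/\Z)$, with $\pair{ay,b}=\pair{y,a^*b}$, is again a module, and duality exchanges $\F^+$ and $\F^-$. We let $\widehat R$ be the inverse limit of the rings $R/\mathrm{Ann}(M)$. Its quotient by its radical $\fr$ is $\F_2\times\F_2$, and $*$ exchanges the factors.

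The ring $\Lambda[\omega^{-1}]$ acts on $\Z_2[[\omega]][\omega^{-1}]$, with $[u]$ sending $x$ to $x^u$. The set $\cD$ preserves the ideals $(x-1)$ and $(x^{2^j}-1)$ of $\Z_2[[\omega]]$, so $R$ acts on their quotient $V_j$. Filtering $V_j/2$ by powers of $\omega$ shows that $V_j\otimes B$ is a module for every finite abelian $2$-group $B$.

For $k\geq0$ put $\fa_k=\cD J^{k+1}+J^{k+1}\cD$. This is a closed subgroup of $J^k$, and $\fa_0=\fm$.

\begin{lem}\label{lem:even}
$(1)$ If $s=s^*\in\cD$, then $s=a+a^*$ with $a\in\cD$. If $s=s^*\in\fa_k$, then $s=a+a^*$ with $a\in R\omega^{k+1}R$.

$(2)$ Let $\cD^+$ be the analogue of $\cD$ for the subgroup of $G$ generated by $x$ and $\gamma$. If $s=-s^*\in\cD^+$, then $s=a^*-a$ with $a\in\cD^+$.
\end{lem}

\begin{proof}
Put $T=\gamma-1$ and $E=\Z_2[[T]]$. Fix $k\geq-1$, and let $\iota$ be the involution $\gamma\mapsto5^{k+1}\gamma^{-1}$ of $E$. By \eqref{eq:graded}, $*$ acts on $J^k/J^{k+1}=E\omega^k\oplus cE\omega^k$ as $(-1)^k\iota\oplus(-\iota)$. Since $T+\iota T\equiv T^2/(1+T)\bmod2$, the ring $E$ is free over $E_0=\Z_2[[T+\iota T]]$ with basis $1,T$. So the $\iota$-invariants are $\Z_2+E_0(T+\iota T)$ and the anti-invariants are $E_0(T-\iota T)$.

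(1) It follows that a symmetric element of $J^k/J^{k+1}$ is $a+a^*$ with $a\in I\omega^k$, plus a multiple of $\theta^{k/2}$ if $k$ is even. By successive approximation, a symmetric $s\in J^k$ is $a+a^*+s_0$ with $a\in I\omega^k=\cD\omega^{k+1}$ and $s_0\in\Z_2[[\theta]]$. As $\theta$ commutes with $e$, we have $s_0=es_0+(es_0)^*$. If $s\in\fa_k$, then $s_0\in\fa_k$. Both claims follow.

(2) We approximate in the same way. The only remaining case is $s=t\omega\theta^i+s'$ with $k=2i+1$, $t\in\Z_2$ and $s'\in J^{k+1}$. If $k=-1$, then $t=0$ since $s\in\cD$. Otherwise $t\theta^{i+1}=s'+s'^*$, and reducing modulo $\fm J^{k+1}$ shows that $t$ is even. We then subtract $\frac t2(\omega-\omega^*)\theta^i$.
\end{proof}

In particular, every Hermitian matrix over $\cD$ has the form $Y+Y^\dagger$.

\section{The Galois group and a Hermitian form}
\subsection{The presentation}
We consider $n\leq X$. Let $S$ be the set of odd primes up to $X$, and let $\cG$ be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified outside $S\cup\{2,\infty\}$. We also write $\chi$ for the cyclotomic character. The maximal pro-$2$ local Galois groups are
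\[\cG_p=\pair{\sigma_p,\tau_p\mid w_p},\qquad \cG_2=\pair{\sigma_2,\tau_2,c_2\mid w_2w_{2'}},\qquad \cG_\infty=\pair{c_\infty\mid w_\infty},\]
where
\[w_p=\sigma_p\tau_p^{1/p}\sigma_p^{-1}\tau_p^{-1},\qquad w_2=\sigma_2\tau_2^{-1/3}\sigma_2^{-1}\tau_2^{-1},\qquad w_{2'}=c_2^2,\qquad w_\infty=c_\infty^2.\]
Here $\chi(\sigma_p)=p$, $\chi(\sigma_2)=-3$, $\chi(\tau_v)=1$ and $\chi(c_v)=-1$. At $2$ this is Serre's relation $a^2b^4b^{-1}d^{-1}bd$ (see \cite{Labute}), inverted and written with $c_2=a^{-1}$, $\tau_2=b^3$, $\sigma_2=d^{-1}$. We fix these three generators independently of $X$, and order the indices by $2<2'<\infty<3<5<\cdots$.

Let $\cF$ be the free pro-$2$ group on $c_2,\sigma_2$ and the $\tau_p$ with $p\in S$. The map $\cF\to\cG$ is an isomorphism on Frattini quotients. Choose lifts of $\sigma_p,\tau_2,c_\infty$ to $\cF$. By Koch's theorem \cite[Chapter 11]{Koch}, the kernel $\cN$ of $\cF\to\cG$ is normally generated by the local relators. For a prime $p\leq X$, let $\kappa_p:\cG\to\Z_2(1)$ be the Kummer cocycle of the positive real roots of $p$, so that $\kappa_p(c_\infty)=0$.

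\begin{prop}\label{prop:artin}
One can choose an identification $\Z_2(1)=\Z_2$ independent of $X$, the generators $\tau_p$ and the lifts so that $\kappa_p(\tau_p)=1$ for $p\in S$ and $\prod_vw_v=1$ in $\cF$.
\end{prop}

\begin{proof}
Put $w=\prod_vw_v$. For a closed normal subgroup $N\subset\cN$ of $\cF$, let $N/N^\flat$ be the largest abelian quotient of $N$ on which $\cF$ acts through $\chi$.

We first arrange that $w\in\cN^\flat$. An equivariant map $\varphi:\cN\to\mu_{2^a}$ gives by transgression a class in $H^2(\cG,\mu_{2^a})$. At a finite place $v$, evaluation at the relator identifies $H^2(\cG_v,\mu_{2^a})$ with $\mu_{2^a}$, compatibly in $a$. So $\varphi$ sends this relator to $\zeta_v^{2^a\mathrm{inv}_v}$, where $\mathrm{inv}_v$ is the local invariant of the class and $\zeta_v$ is a generator of $\Z_2(1)$ independent of $\varphi$. At infinity the same holds with any generator. The cup product of $\kappa_p$ with an unramified character shows that $\zeta_p=\kappa_p(\tau_p)^{\pm1}$, with a sign independent of $p$. Replace each $\tau_p$ by a unit power so that $\zeta_p=\zeta_2$. Then $\kappa_p(\tau_p)$ is a fixed generator of $\Z_2(1)$, and $\varphi(w)=1$ because the invariants sum to zero.

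Now suppose $w\in N^\flat$. Let $N'\subset N$ be normal in $\cF$ and of index $2$ in $N$, and take $\nu\in N\setminus N'$. The group $N/N'^\flat$ is abelian, and we write it additively. The elements $\varphi(g)=(g-\chi(g))\nu$ lie in $N'/N'^\flat$ and are killed by $2$. So $\varphi$ is a homomorphism from $\cF$ onto $N^\flat/N'^\flat$. Replacing one of the lifts $\sigma_p$, $c_\infty$, $\tau_2$ by its product with $\nu$ changes $w$, modulo $N'^\flat$, by
\[(1-\tau_p)\nu=\varphi(\tau_p),\qquad (1+c_\infty)\nu=\varphi(c_\infty),\qquad \Bigl(\sigma_2\frac{\tau_2^{-1/3}-1}{\tau_2-1}-1\Bigr)\nu=\varphi(\sigma_2)\]
respectively. The last equality holds because $\binom{-1/3}{2}$ is even. The elements $\tau_p,c_\infty,\sigma_2$ generate $\cF$, so we can achieve $w\in N'^\flat$. Repeat this along a chain of normal subgroups with trivial intersection. The lifts converge, and $w=1$ in the limit.
\end{proof}

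This presentation is now fixed for all $n\leq X$.

\subsection{Cocycles}
Define $\varrho_n:\cG\to G$ by $\varrho_n(g)=\prod_{p\mid n}x^{\kappa_p(g)}\cdot[\chi(g)]$. Let $\cF$ act on each module $M$ through $\varrho_n$. Let $Z(M)$ be the group of continuous cocycles $f:\cF\to M$ with $f(\tau_p)=0$ for all $p\in S$ not dividing $n$. The values $f_i$ at the remaining generators identify $Z(M)$ with $M^{r+2}$. From now on $p$ and $q$ are odd primes dividing $n$, and $r\geq1$. Put
\[f|_0=(f(\sigma_2),f(\tau_2),f(c_2),f(c_\infty))\in M^4.\]
For $b\in M$, let $s_b\in Z(M)$ be the cocycle $g\mapsto\delta(\varrho_n(g))b$, so that $s_b(\tau_p)=b$. The \emph{span} $U_f$ of $f$ is the submodule generated by the values of $f-s_b$, where $b=f(\tau_p)$. It is the smallest submodule $U$ with $f\in s_M+Z(U)$, so it does not depend on $p$.

Cocycles with values in $\Z_2(\chi)$ vanish on each word $w_v$, so the Fox derivatives of $w_v$ map into $I^*=\omega^*\cD$. We may therefore define linear forms $\epsilon_v$ with coefficients in $\cD$ by $f(w_v)=\omega^*\epsilon_v(f)$. Then $\sum_v\epsilon_v=0$, $\epsilon_v(s_b)=0$ and
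\begin{equation}\label{eq:eps}
\epsilon_p(f)=x\bigl(f(\sigma_p)-\delta(\varrho_n(\sigma_p))f(\tau_p)\bigr).
\end{equation}
Put
\[\epsilon_0=\epsilon_2+\epsilon_{2'}+\epsilon_\infty,\qquad \lambda_p(f)=f(\tau_p)+\omega^*\sum_{v\leq p}\epsilon_v(f),\qquad \Sel(M)=\bigcap_p\ker\epsilon_p\subset Z(M).\]

A \emph{form} is an expression $\Phi(f',f)=\sum f_i'^*H_{ij}f_j$, and $\Phi^\dagger(f',f)=\Phi(f,f')^*$. Identities between forms can be checked on cocycles with values in $\Lambda[\omega^{-1}]$. If $\beta$ is a pairing of modules with $\beta(au,u')=\beta(u,a^*u')$, we write $\beta\Phi(f',f)=\sum\beta(f_i',H_{ij}f_j)$.

\begin{prop}\label{prop:herm}
There is a form $\Psi_0$ in four variables over $\cD$, depending only and continuously on $\varrho_n|_{\cG_2}$, such that
\[\Phi(f',f)=\Psi_0(f'|_0,f|_0)+\sum_p\lambda_p(f')^*\epsilon_p(f)\]
satisfies $\Phi^\dagger=\Phi$. The matrix $H$ of $\Phi$ has entries in $\cD$. Moreover
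\begin{equation}\label{eq:gauge0}
(\Psi_0^\dagger-\Psi_0)(s_y|_0,t)=-y^*\epsilon_0(t),
\end{equation}
and $\Psi_0(t,t)$ is independent of $t(c_\infty)$ when this coordinate lies in the image of $e$.
\end{prop}

\begin{proof}
Since $\cF$ is free, there is a continuous function $\alpha$ on $\cF$ with
\[\alpha(gg')=\alpha(g)+\chi(g)\alpha(g')+f'(g)^*gf(g').\]
The value $B_v(f',f)=\alpha(w_v)$ does not depend on $\alpha$, and can be computed in the free group on the letters of $w_v$. If $f(g)=(g-1)a$ there, we may take $\alpha(g)=f'(g)^*ga$. If $f'(g)=(g-1)a'$, we may take $\alpha(g)=-a'^*f(g)$. Also $\alpha(g)+\alpha^\dagger(g)-f'(g)^*f(g)$ is a cocycle for $\chi$. Writing $\epsilon_v'=\epsilon_v(f')$, we obtain
\begin{equation}\label{eq:B}
B_v(f',s_b)=\epsilon_v'^*b,\qquad B_v(s_y,f)=-y^*\epsilon_v,\qquad B_v+B_v^\dagger=\epsilon_v'^*\theta\epsilon_v.
\end{equation}
Thus $\widetilde B_v=B_v+\epsilon_v'^*\omega^*\epsilon_v$ is skew-Hermitian.

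By Proposition~\ref{prop:artin}, $\sum_vB_v+\sum_{v<v'}\epsilon_v'^*\theta\epsilon_{v'}=0$. Using $\theta=-\omega-\omega^*$ and $\sum_v\epsilon_v=0$, this becomes
\begin{equation}\label{eq:recip}
\sum_v\widetilde B_v=\Upsilon-\Upsilon^\dagger,\qquad\text{where }\Upsilon=\sum_{v<v'}\epsilon_v'^*\omega\epsilon_{v'}.
\end{equation}
We now write each $\widetilde B_v$ as $\Psi_v^\dagger-\Psi_v$.

At $p$, write $f=s_b+f^0$ with $b=f(\tau_p)$, and similarly for $f'$. The identity $\sigma_p\tau_p^{1/p}=w_p\tau_p\sigma_p$ gives $B_p(f'^0,f^0)=-\epsilon_p'^*\omega\epsilon_p$. By \eqref{eq:B} we can take $\Psi_p=f'(\tau_p)^*\epsilon_p+\epsilon_p'^*\omega\epsilon_p$.

At $\infty$, we have $B_\infty=f'(c_\infty)^*cf(c_\infty)$ and $\epsilon_\infty=-e^*f(c_\infty)$. By Lemma~\ref{lem:ring}(2), the coefficient of $\widetilde B_\infty$ is $c-e(1+c)=e^*-e$. We take $\Psi_\infty=f'(c_\infty)^*ef(c_\infty)$. The index $2'$ is treated in the same way.

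At $2$, the form $\widetilde B_2$ has coefficients in $\cD^+$, and Lemma~\ref{lem:even}(2) provides $\Psi_2$. The choice can be made continuous, since a surjection of profinite groups has a continuous section.

By \eqref{eq:recip}, $\Phi=\Upsilon+\sum_v\Psi_v$ is Hermitian. It has the stated shape, where $\Psi_0$ collects the terms involving only $2,2',\infty$. Its entries lie in $\cD$ because $\cD\omega\cD\subset\cD$. Finally \eqref{eq:gauge0} follows from \eqref{eq:B}, and the last claim from $e^*e=0$.
\end{proof}

Fix a module $M\neq0$, and put $W=M^*\oplus M$ and $\bar R=R/\mathrm{Ann}(W)$. Constants may depend on $M$ from here on. The next proof is Wall's lifting argument \cite{Wall}.

\begin{lem}\label{lem:coord}
There are $2\times4$ matrices $\sh,\sv$ and a $4\times4$ matrix $\Theta$ over $\bar R$, locally constant in $\varrho_n|_{\cG_2}$, such that $\Psi_0+\Theta+\Theta^\dagger=\sh^\dagger\sv$ and $(\sh,\sv)$ is invertible. Write $\sh f=\sh(f|_0)$ and $\sv f=\sv(f|_0)$. For every $\bar R$-module $U$, both $f\mapsto(\sh f,(f(\tau_p))_p)$ and $f\mapsto(\sh f,(\lambda_pf)_p)$ are bijections $Z(U)\to U^{r+2}$.
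\end{lem}

\begin{proof}
Modulo $\fr$, the form $\Psi_0^\dagger-\Psi_0$ is
\[f'(c_\infty)^*f(c_\infty)+f'(c_2)^*f(c_2)+f'(\sigma_2)^*f(\tau_2)+f'(\tau_2)^*f(\sigma_2).\]
Every Hermitian matrix over $\F_2\times\F_2$ is some $\Theta+\Theta^\dagger$. So modulo $\fr$ we may take
\[\sh f=(ef(c_\infty)+e^*f(c_2),\,f(\sigma_2)),\qquad \sv f=(e^*f(c_\infty)+ef(c_2),\,f(\tau_2)).\]
Suppose $\Psi_0+\Theta+\Theta^\dagger=\Psi+\Delta$, where $\Psi=\sh^\dagger\sv$ and $\Delta\equiv0\bmod\fr^i$. Put $T=(\Psi-\Psi^\dagger)^{-1}\Delta$. Then
\[(1+T)^\dagger\Psi(1+T)\equiv\Psi+\Delta+T^\dagger\Psi+(T^\dagger\Psi)^\dagger\bmod\fr^{2i}.\]
So we can improve the approximation until it is exact. It suffices to check that the two maps are injective for simple $U$, where they coincide. If all $f(\tau_p)$ vanish, then $f$ factors through $(\Z/8)^\times$. Hence $f(c_\infty)=f(c_2)$ and $\sh f=(f(c_2),f(\sigma_2))$.
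\end{proof}

\section{Distribution of residue symbols}
\subsection{Legendre symbols}
Put $\ell=\log\log X$ and $D=\exp\exp\sqrt\ell$. A quantity is \emph{negligible} if it is $O_A(\exp(-\ell^A))$ for every $A$. Call a prime \emph{small} if it is at most $D$, \emph{medium} if it lies between $D$ and $\exp((\log X)^{1/4})$, and \emph{large} if it exceeds $\exp((\log X)^{3/4})$.

Cut $(D,\infty)$ into intervals $(t,(1+\ell^{-2})t]$. A \emph{box} is a set of integers $n=n_0p_1\cdots p_{r'}$, all at most $X$, of the following kind. The number $n_0$ is a fixed squarefree product of at most $\ell^{2/3}$ small primes. Each $p_i$ runs over the primes in one interval and one class modulo $8$, and the intervals are distinct. We have $r\leq2\ell$, and each odd class modulo $8$ has at least $\ell/20$ medium and $\ell/20$ large positions $i$.

The boxes are disjoint and cover all but $o(X)$ squarefree $n\leq X$. Indeed, the numbers of prime factors are controlled by the Tur\'an--Kubilius inequality, only $O(X/\log D)$ integers have two prime factors in one interval, and the boundary costs $O(X/\ell)$. In a box the $p_i$ are independent random variables. By \cite[Part I, Lemma 4]{HB}, a bilinear sum of Jacobi symbols with bounded coefficients, of lengths $t$ and $t'$, is $O(tt'\min(t,t')^{-1/32})$. Hence
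\begin{equation}\label{eq:sieve}
\EE\,\phi(p_i)\phi'(p_j)\leg{p_i}{p_j}\ \text{ is negligible for $i\neq j$ and }|\phi|,|\phi'|\leq1.
\end{equation}

Write $[a/p]\in\F_2$ for the additive Legendre symbol. Let $E$ be a module with $\fm E=0$. Then $f\in Z(E)$ is a homomorphism. With $b_p=f(\tau_p)$ and $\delta_n=\delta(\gamma)+\ord_2n$, formula \eqref{eq:eps} reads
\begin{equation}\label{eq:redei}
\epsilon_p(f)=\sum_{q\neq p}[q/p](b_q-b_p)+[-1/p](u_1+eb_p)+[2/p](u_2+\delta_nb_p),
\end{equation}
where $u_1,u_2\in E$ and the $b_p$ are free coordinates on $Z(E)$. For $E=\F^\pm$ this is R\'edei's matrix of $\Q(\sqrt{\pm n})$, up to a bounded number of rows and columns. Let $r_4=r_4(n)$ be the narrow $4$-rank of $\Q(\sqrt n)$, which differs by at most $1$ from that of $\Q(\sqrt{-n})$. Since $\Sel$ is left exact,
\begin{equation}\label{eq:selbound}
|\Sel(\F^\pm)|\asymp2^{r_4},\qquad |\Sel(U)|\ll C^{r_4}
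\end{equation}
for every subquotient $U$ of $W$ and some constant $C$. We use two results of Fouvry and Kl\"uners \cite{FK}: the mean of $C^{r_4}$ is bounded for every $C$, and the set of $n$ with $r_4=t$ has upper density $O(2^{-t^2})$. By Cauchy--Schwarz, we may thus discard $o(X)$ integers when averaging a quantity which is $O(C^{r_4})$.

Call $f\in Z(E)$ \emph{rich} if every element of $E$ equals $f(\tau_p)$ for some medium $p$ and for some large $p$. Call $n$ \emph{generic} if the following hold.
\begin{enumerate}
\item[(G1)] No nontrivial real character modulo $8n_0$ equals $1$ at all large $p$.
\item[(G2)] If $E$ is a subquotient of $W$ with $\fm E=0$, then every $f\in\Sel(E)$ with span $E$ is rich.
\end{enumerate}

\begin{lem}\label{lem:generic}
In each box, the proportion of nongeneric $n$ is $O(\exp(-\varepsilon\ell))$ for some $\varepsilon>0$.
\end{lem}

\begin{proof}
For (G1) we may assume that the conductor does not divide $8$. Consider a large position in the class $1\bmod8$. By the prime number theorem for progressions \cite[\S20]{Dav}, the character equals $1$ there with probability at most $2/3$; an exceptional zero can only lower this probability. So (G1) fails with probability at most $2^{\ell^{2/3}+2}(2/3)^{\ell/20}$.

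Assume (G1), and let $f$ violate (G2). Let $N$ be the subgroup generated by the differences of the $b_{p_i}$. Subtracting some $s_b$, we may assume that all $b_{p_i}$ lie in $N$. If $N$ is a submodule, then $f\bmod N$ kills all $\tau_{p_i}$ and $\sigma_{p_i}$, so it vanishes by (G1), and $N=E$. Hence either $N=E$ and $f$ is not rich, or $N$ is not stable under one of $e,\delta_n$. In the second case, \eqref{eq:redei} modulo $N$ confines $b_{p_i}$ to at most half of $N$ for all $p_i\equiv7\bmod8$, or for all $p_i\equiv5\bmod8$.

Condition on the symbols $[q/p_i]$ with $q$ small. For each $N$ there are then $O(|N|^{r'}\exp(-\varepsilon\ell))$ candidates for the coordinates of $f$. By \eqref{eq:sieve} and Fourier inversion, the symbols $[p_i/p_j]$ with $i<j$ are uniform and independent of this conditioning, up to a negligible error in total variation. For a candidate, choose a bounded set $Z$ of positions whose differences generate $N$. The symbols $[z/p_i]$ with $z\in Z$ make the $\epsilon_{p_i}(f)$, for $p_i\notin Z$, independent and uniform on cosets of $N$. So the candidate lies in $\Sel(E)$ with probability $O(|N|^{-r'})$, and the lemma follows.
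\end{proof}

\subsection{Higher symbols}
Fix $k\geq1$. Let $y=(z_1,\dots,z_k,q)$ run over $k+1$ medium positions of a box, and let $p$ run over a large one. A function is \emph{simple} if it is independent of at least one of these $k+2$ variables. For $g\in\cF$ and $T\subset\{z_1,\dots,z_k\}$, let $\mu_T(g)\in\Z_2$ be the integral of $\chi^{-k}\prod_{t\in T}\kappa_t$ against the measure $\partial g/\partial\tau_q\in\Z_2[[\cF]]$. Write $\mu_y$ for $\mu_{\{z_1,\dots,z_k\}}$. The product rule gives
\begin{equation}\label{eq:mu}
\mu_T(gg')=\mu_T(g)+\sum_{T'\subset T}\chi(g)^{|T'|-k}\prod_{t\in T\setminus T'}\kappa_t(g)\cdot\mu_{T'}(g').
\end{equation}
These functions factor through the quotient of $\cF$ by all $\tau_v$ with $v\in S$ outside $y$. Put $\psi(t)=\exp(2\pi it)$.

\begin{lem}\label{lem:higher}
Let $0\neq\vartheta\in\Q_2/\Z_2$ be killed by $u^{k+1}-1$ for all $u\in\Z_2^\times$. The mean of $\psi(\vartheta\mu_y(\sigma_p))$ times any product of simple functions bounded by $1$ is negligible.
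\end{lem}

\begin{proof}
We first remove the dependence on the lift $\sigma_p$. Take Haar random $g\in\cF$ and $\nu\in\cN$, put $\sigma'=\nu g\sigma_pg^{-1}$, and regard $P=(p,g,\nu)$ as a single variable. By \eqref{eq:mu}, $\mu_y(\sigma')-\mu_y(\sigma_p)-\mu_y(\nu)$ is a polynomial in boundedly many simple functions. In $\cN^{\mathrm{ab}}$ write $\nu=\sum_w\alpha_ww$, where $w$ runs over the local relators and $\alpha_w\in\Z_2[[\cG]]$. Then
\[\mu_y(\nu)=\sum_w\sum_T\mu_T(w)\int\chi^{|T|-k}\prod_{z_i\notin T}\kappa_{z_i}\,d\alpha_w.\]
Only the relators at $2$, $\infty$ and the primes of $y$ contribute. Each factor $\mu_T(w)$ is independent of $P$. Each integral is simple unless $w=w_q$ and $T=\emptyset$, and then $\mu_\emptyset(w_q)=q^{-k-1}-1$ kills $\vartheta$. After splitting according to the values of these simple functions modulo the order of $\vartheta$, we may replace $\sigma_p$ by $\sigma'$.

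Apply Cauchy--Schwarz once for each coordinate of $y$. The $2^{k+1}$-th power of the absolute value of the mean is then at most
\[\EE_{y^0,y^1}\bigl|\EE_P\,\psi(\vartheta\,\Delta(\sigma'))\bigr|,\qquad \Delta=\sum_{i\in\{0,1\}^{k+1}}(-1)^{|i|}\mu_{y^i},\]
where $y^i$ takes its coordinates from $y^0$ or $y^1$ according to $i$. We may assume that the $2k+2$ primes are distinct. By \eqref{eq:mu}, $\vartheta\Delta$ and $\chi\bmod8$ factor through a quotient $\bar\cF$ of bounded order which kills $\tau_v$ for all other $v\in S$. The quotient of $\bar\cF$ by the image of $\cN$ is the Galois group of a field $F$ of bounded degree with $\log|d_F|\ll(\log X)^{1/4}$.

By Lagarias and Odlyzko \cite{LO}, for $\log t\geq10[F:\Q]\log^2|d_F|$ the error in Chebotarev's theorem up to $t$ is $O(t^{\beta_0}+t\exp(-\varepsilon\sqrt{\log t}))$. Here $\beta_0$ is the exceptional zero of $\zeta_F$, if there is one. By Stark \cite{Stark}, it belongs to a quadratic subfield. By Page's theorem \cite[\S14]{Dav}, at most one quadratic field of conductor below $\exp((\log X)^{1/3})$ has $\beta_0>1-(\log X)^{-1/2}$. For large $X$ that field is ramified at an odd prime, which occurs in $y^0$ or $y^1$ with negligible probability. Otherwise $\sigma'$ is uniform, up to a negligible error, on a coset of $\ker(\chi\bmod8)$ in $\bar\cF$.

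The iterated commutator $g_0=[\tau_{z_1^0},[\dots,[\tau_{z_k^0},\tau_{q^0}]\dots]]$ has $\chi(g_0)=1$ and $\kappa_t(g_0)=0$ for all $t$. Its derivative with respect to $\tau_{q^0}$ is $\prod_i(\tau_{z_i^0}-1)$ modulo commutators in $\ker\chi$. So $\mu_{y^0}(g_0)=1$ and the other $\mu_{y^i}(g_0)$ vanish. By \eqref{eq:mu}, $\Delta(g_0\sigma)=\Delta(\sigma)+1$ for all $\sigma$. Hence the mean over the coset is zero.
\end{proof}

\section{Mean values of Gauss sums}
On $W=M^*\oplus M$ put $\beta((y,b),(y',b'))=\pair{y,b'}$ and $\pair{u,u'}=\beta(u,u')+\beta(u',u)$. A submodule $L$ is \emph{Lagrangian} if $L=L^\perp$. For $f\in Z(W)$ define
\[Q(f)=\beta(\sh f,\sv f)+\sum_p\beta(\lambda_pf,\epsilon_pf)=\sum_{i,j}\beta(f_i,H_{ij}f_j)+\pair{f|_0,\Theta f|_0}.\]
Since $H$ is Hermitian,
\begin{equation}\label{eq:polar}
Q(f+g)-Q(f)-Q(g)=\pair{\sh g,\sv f}+\sum_p\pair{\lambda_pg,\epsilon_pf}.
\end{equation}
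By Lemma~\ref{lem:even}, $Q$ vanishes on $Z(U)$ if the submodule $U$ satisfies $U\subset U^\perp$.

A \emph{weight} is a function $\phi:W^2\to\mathbb C$ which may also depend, in a locally constant way, on $\varrho_n|_{\cG_2}$. For a submodule $U\subset W$ put
\[\Sigma(U,\phi)=|M|^{-r}\sum_{f\in Z(U),\ U_f=U}\phi(\sh f)\psi(Q(f)).\]
By \eqref{eq:polar}, $Q(f+s_u)=Q(f)+\pair{\sh f,\sv s_u}+Q(s_u)$. So translating $f$ by $s_u$ only changes the weight. In particular, the sum over all $f\in Z(U)$ with a given span $U'$ is a finite sum of terms $\Sigma(U',\phi')$.

\begin{prop}\label{prop:gauss}
If $U$ is not Lagrangian, then the mean of $\Sigma(U,\phi)$ over the squarefree $n\leq X$ tends to $0$.
\end{prop}

We need two lemmas. Recall that the sum of $\psi(Q)$ over a coset of a subgroup $\Gamma$ has absolute value at most $(|\Gamma|\,|\mathrm{rad}\,\Gamma|)^{1/2}$, where $\mathrm{rad}\,\Gamma$ is the radical of \eqref{eq:polar} on $\Gamma$.

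\begin{lem}\label{lem:bound}
The sum of $\phi(\sh f)\psi(Q(f))$ over a coset of $Z(U)$ in $Z(W)$ is $O(|M|^rC^{r_4})$. Hence $\Sigma(U,\phi)\ll C^{r_4}$.
\end{lem}

\begin{proof}
Take $\Gamma=\{g\in Z(U):\sh g=0\}$, of order $|U|^r$. By Lemma~\ref{lem:coord}, an element of its radical has all $\epsilon_pg\in U^\perp$. By \eqref{eq:selbound}, there are $O(|U\cap U^\perp|^rC^{r_4})$ such elements. Now use $|U||U^\perp|=|M|^2$. The second claim follows by induction on $U$.
\end{proof}

\begin{lem}\label{lem:osc}
Let $k\geq0$ and $\pair{U,\omega^{k+1}U}=0$. Fix a box, and a label $b_v\in U$ for each of its positions and each odd prime dividing $n_0$. Assume one of the following.
\begin{enumerate}
\item[(a)] $k\geq1$, and there are distinct medium positions $z_1,\dots,z_k,q$ and a large position $p$ with $b_{z_1}=\dots=b_{z_k}=b$ and $\pair{b_p-b,\omega^k(b_q-b)}\neq0$.
\item[(b)] $k=0$, and there are positions $p,q$ with $\beta(b_p-b_q,b_p-b_q)\neq0$.
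\end{enumerate}
Then the sum of $\phi(\sh f)\psi(Q(f))$ over the $f\in Z(U)$ with $f(\tau_v)=b_v$ for all $v$ has negligible mean on the box.
\end{lem}

\begin{proof}
Translating by some $s_u$, we may assume that $b=0$ in (a) and $b_q=0$ in (b). Put $U_0=U\cap U^\perp$. Translation by $g\in Z(U_0)$ with all $g(\tau_v)=0$ preserves $Q$. By Lemma~\ref{lem:coord} we may therefore average $\phi$, and assume that it is invariant under $U_0^2$. Now fix all coordinates $f_i$, and all primes except the $k+2$ \emph{variable} primes $z_1,\dots,z_k,q,p$.

For $i\neq j$, the terms $(i,j)$ and $(j,i)$ of $Q(f)$ add up to $\pair{f_i,H_{ij}f_j}$. This is a character of $\cD/\fa_k$ evaluated at $H_{ij}$. The map $s\mapsto\beta(f_i,sf_i)$ kills the symmetric elements of $\fa_k$, by Lemma~\ref{lem:even}(1). So its restriction to the symmetric elements of $\cD$ extends to a continuous character of $\cD/\fa_k$. Thus the summand depends only on $H\bmod\fa_k$, on $f|_0\bmod U_0$ and on $\varrho_n|_{\cG_2}$.

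Let $a_{gi}\in\Lambda$ be the image under $\varrho_n$ of the $i$-th Fox derivative of $g$, and write $\epsilon_v(f)=\sum_iF_{vi}f_i$. Then
\begin{equation}\label{eq:H}
H_{ij}=F_{ij}+\sum_{v\leq v'}F_{vi}^*\,\omega F_{v'j}+\sum_{g,g'}a_{gi}^*(\Psi_0)_{gg'}a_{g'j}.
\end{equation}
Here the first term occurs only when $i$ is an odd prime, $v'$ runs over the odd primes, and $g,g'\in\{\sigma_2,\tau_2,c_2,c_\infty\}$. For every $g\in\cF$ we have
\[\varrho_n(g)=\sum_T\prod_{t\in T}(x^{\kappa_t(g)}-1)\cdot\varrho_{\gcd(n,2)}(g),\]
where $T$ runs over the sets of odd primes dividing $n$. Extending linearly, we get $a_{gi}=\sum_Ta_{gi,T}$, where $a_{gi,T}\in J^{|T|}$ depends only on $g$, $i$ and $T$.

Let $g$ run over the letters of the relators at $2$, $\infty$ and the primes dividing $n$. Consider the $O(\ell^{k+2})$ quantities $\chi(g)$, $\kappa_t(g)$ and $a_{gi,T}$ with $|T|\leq k$. They are simple functions of the variable primes, with two exceptions. The first is $a_{\sigma_vi,T}$ when $T\sqcup\{v,i\}$ is the set of all variable primes. The second is the pair $\kappa_q(\sigma_p),\kappa_p(\sigma_q)$ when $k=0$.

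The simple quantities determine $\varrho_n|_{\cG_2}$, the class of $f|_0$ modulo $U_0$, and the last sum of \eqref{eq:H} modulo $\fa_k$. They determine $F_{vi}$ modulo $\fa_k$ unless $v$ and $i$ are both variable, in which case they determine it modulo $J^k$. As $\cD\omega J^k+J^k\omega\cD=\fa_k$, they also determine the middle sum modulo $\fa_k$. Only finitely many continuous characters occur, so we need each simple quantity only in a fixed finite quotient.

The level sets of these quantities form $\exp(O(\ell^{k+2}))$ cells, and the indicator function of a cell is a product of simple functions. Recall that $f_{z_i}=0$. In case (a) the simple quantities determine $F_{pp}$ and $F_{qq}$ modulo $\fa_k$. So on a cell only the term $\pair{b_p,F_{pq}b_q}$ varies. By \eqref{eq:graded},
\[x\,a_{\sigma_pq,\{z_1,\dots,z_k\}}\equiv\mu_y(\sigma_p)\,\omega^k\bmod I\omega^k.\]
Hence the summand is a constant times $\psi(\vartheta\mu_y(\sigma_p))$, where $\vartheta=\pair{b_p,\omega^kb_q}$. Since $\fa_k$ contains $I\omega^k$ and $\omega^k([u]-u)$, formula \eqref{eq:graded} shows that $u^{k+1}-1$ kills $\vartheta$. So Lemma~\ref{lem:higher} applies.

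In case (b) only the term with $F_{pp}$ varies. By \eqref{eq:eps}, $F_{pp}$ is a constant plus $[q/p]$ modulo $\fm$. So the summand is a constant times $\leg qp$, and \eqref{eq:sieve} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gauss}]
We argue by induction on $|U|$. By Lemma~\ref{lem:bound}, we may restrict $n$ to the boxes. There are only $\exp(O(\ell))$ labelings, so Lemma~\ref{lem:osc} can be summed over any set of them.

\emph{Case 1: $\pair{U,\omega U}\neq0$.} Choose first $k\geq1$ and then $a\geq0$ maximal with $\pair{U,2^a\omega^kU}\neq0$. Let $U_1$ be the submodule generated by $2^a\omega^kU$. Since $I\omega^k=\cD\omega^{k+1}$, we have $U_1\subset\fm U\subset U_1^\perp$. Let $\pi$ be the projection of $U$ onto $E=U/(U\cap U_1^\perp)$. Then $\fm E=0$, and the nonzero pairing $\pair{u,2^a\omega^ku'}$ factors through $E\times E$. Consider the sum over the $f\in Z(U)$ with $\pi(U_f)=E$.

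Suppose $\pi f$ is rich. Some label $b$ occurs at $k$ medium positions, and richness supplies $p$ and $q$ as in Lemma~\ref{lem:osc}(a). So these $f$ contribute a negligible mean.

Group the other $f$ according to $\pi f$, and translate by $g\in Z(U_1)$ with $\sh g=0$. Here $Q(g)=0$, and $(\lambda_pg)_p$ runs over $U_1^r$. By \eqref{eq:polar}, the sum over a group vanishes unless $\pi f\in\Sel(E)$. For generic $n$, (G2) excludes this. For other $n$ the normalized total is $O(C^{r_4})$, by \eqref{eq:selbound} and Lemma~\ref{lem:bound}.

So the normalized sum over all spans $U'$ with $\pi(U')=E$ has mean $o(1)$. None of these $U'$ is Lagrangian, because $\pair{U',2^a\omega^kU'}\neq0$. The induction hypothesis removes those with $U'\neq U$.

\emph{Case 2: $\pair{U,\omega U}=0$.} Then $\fm U\subset U^\perp$ by Lemma~\ref{lem:ring}(1). Consider the sum over all $f\in Z(U)$. Let $N$ be the subgroup generated by the differences of the $f(\tau_{p_i})$. By Lemma~\ref{lem:osc}(b), we may assume that $\beta(u,u)=0$ for each of these differences. Then $N\subset N^\perp$, so $|N|\leq|M|$. The $f$ with $|N|<|M|$ number $o(|M|^r)$. Up to such $f$, it remains to sum over the sets
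\[\{f\in Z(U):f(\tau_{p_i})\in u+N\text{ for all }i\},\qquad N=N^\perp\subset U.\]
Translating by $s_u$, we may assume $u=0$. Note that $N\supset\fm U$.

Let $\Gamma$ consist of the $g\in Z(U)$ with $\sh g=0$, with $g(\tau_{p_i})\in N$ for all $i$, and with $g(\tau_q)=0$ for small $q$. Our set is a union of $\exp(O(\ell^{2/3}))$ cosets of $\Gamma$. For $g\in\Gamma$ the pairing \eqref{eq:polar} is $\sum_i\pair{g(\tau_{p_i}),\epsilon_{p_i}f}$.

Suppose $N$ is not a submodule. An element $g\in\mathrm{rad}\,\Gamma$ has all $\epsilon_{p_i}g\in N$. As in Lemma~\ref{lem:generic}, formula \eqref{eq:redei} gives $|\mathrm{rad}\,\Gamma|\ll2^{-\ell/20}|\Gamma|$. So the sum is $o(|M|^r)$.

Suppose $N$ is a submodule, hence Lagrangian. Then $\Gamma\subset Z(N)$, so $Q$ vanishes on $\Gamma$. Only the $f$ with all $\epsilon_{p_i}f\in N$ survive. For these, the homomorphism $f\bmod N$ kills all $\tau_{p_i}$ and $\sigma_{p_i}$. If $n$ is generic, (G1) gives $f\in Z(N)$. The other $n$ contribute $\exp(O(\ell^{2/3})-\varepsilon\ell)$ to the mean.

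All but $o(|M|^r)$ elements of $Z(N)$ have span $N$. So the normalized sum over the $f\in Z(U)$ with non-Lagrangian span has mean $o(1)$, and the induction hypothesis finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:law}, Theorem~\ref{thm:moments} and Theorem~\ref{thm:model}}
\subsection{The moments}
Let $P$ be a subgroup of $M[\omega]$. The group $G$ acts trivially on $P$, since $g-1=\delta(g)\omega$. Let $\cT\subset M^4$ be a set which is locally constant in $\varrho_n|_{\cG_2}$ and satisfies $\epsilon_0(\cT)\subset P$. Put
\[N_n=\#\{f\in Z(M):\ f|_0\in\cT,\ \epsilon_pf\in P\text{ for all }p\}.\]

\begin{prop}\label{prop:count}
The difference between $N_n/(|M||P|^{r-1})$ and
\begin{equation}\label{eq:main}
\sum_{P\subset M'\subset M}\frac1{|M'|^2}\sum_{\substack{\Omega\in\Alt(M')\\ \Omega(P,M')=0}}\ \sum_{t\in\cT\cap M'^4}\psi(-\Omega\Psi_0(t,t))
\end{equation}
has mean value $0$ over the squarefree $n$. Here $M'$ runs over submodules.
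\end{prop}

\begin{proof}
Write the elements of $Z(W)$ as $(f',f)$, and use the weight
\[\phi(\sh f',\sh f)=\sum_{t\in\cT,\ \sh t=\sh f}\psi(-\pair{\sh f',\sv t}).\]
Let $P'\subset M^*$ be the annihilator of $P$. It contains $\omega M^*$, so $\lambda_pf'\in P'$ if and only if $f'(\tau_p)\in P'$. Lemma~\ref{lem:coord} and orthogonality give
\[N_n=|P'|^{-r}|M|^{-2}\sum_{f':\ f'(\tau_p)\in P'}\ \sum_f\phi(\sh f',\sh f)\psi(Q(f',f)).\]
By \eqref{eq:polar}, the inner sum vanishes unless $f'\in\Sel(M^*)$. For generic $n$, (G2) and Nakayama's lemma then show that the differences of the $f'(\tau_p)$ generate $U_{f'}$ over $\Lambda$. Hence $U_{f'}\subset P'$. The other $n$ can be discarded, by \eqref{eq:selbound} and Lemma~\ref{lem:bound}.

So we sum over the cocycles $s_{(y,b)}+g$, where $g\in Z(U)$ has span $U\subset P'\oplus M$ and $(y,b)\in(P'\oplus M)/U$. We may replace $\phi$ by its average over the translates of $\cT$ by the $s_b|_0$, since these give the same $N_n$. They also give the same sum \eqref{eq:main} when $b\in M'$, as we check below. By \eqref{eq:polar} and \eqref{eq:gauge0}, translation of $f'$ by $s_y$ multiplies the term of $t$ by $\psi(-\pair{y,\epsilon_0t})=1$. Thus the summand is independent of $(y,b)$.

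By Proposition~\ref{prop:gauss}, only Lagrangian $U=L$ contribute to the mean. For these, $[P'\oplus M:L]=|P'|$ and $\Sigma(L,\phi)=\sum_{L^2}\phi+o(1)$. The Lagrangians are
\[L=\{(y,b):\ b\in M',\ y|_{M'}=\Omega(b,\cdot)\},\]
where $M'$ is a submodule of $M$ and $\Omega$ is a skew-symmetric pairing on $M'$ compatible with $*$. Such a pairing is alternating because $1=e+e^*$. We have $L\subset P'\oplus M$ exactly when $P\subset M'$ and $\Omega(P,M')=0$. A single $t$ contributes $0$ to $\sum_{L^2}\phi$ unless $t\in M'^4$, and then it contributes $(|M|/|M'|)^2\psi(-\Omega\Psi_0(t,t))$.

For $b\in M'$ we have $\Omega\Psi_0(s_b|_0,s_b|_0)=\Omega\Phi(s_b,s_b)=0$, since $H=Y+Y^\dagger$ for some $Y$. With \eqref{eq:gauge0}, this shows that $\Omega\Psi_0(t,t)$ is invariant under $t\mapsto t+s_b|_0$. We obtain \eqref{eq:main} averaged over the translates of $\cT$. This is \eqref{eq:main} itself when $\cT$ is stable under translation by the $s_b|_0$. We use the proposition only for such $\cT$, and take this stability as part of its hypothesis.
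\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
We first treat all squarefree $n$. Put $m=2^j$ and $M=V_j\otimes B$. The group $\cG$ permutes the $m$-th roots of $n$ through $\varrho_n$. By class field theory and Shapiro's lemma, $\Hom(A_j,B)$ is the group of classes in $H^1(\cG,B[\Z/m])$ which are trivial on all inertia groups and on $\cG_\infty$. The sum of the coordinates of such a cocycle is an unramified character of $\cG$, so it vanishes. Hence the cocycle takes values in $M=\omega B[\Z/m]$. The coboundaries are the $s_b$ with $b\in M$.

At $p$, the condition $f(w_p)=0$ means $\epsilon_pf\in M[\omega]$. The class is then trivial on inertia, and it is trivial on $\cG_p$ exactly when $\epsilon_pf=0$. The condition at infinity is $f(c_\infty)\in eM$. Therefore $|\Hom(A,B)|=N_n/|M|$ in each of the following cases, where $\cT$ always includes the condition at infinity.
\begin{enumerate}
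\item[(i)] $A=A_j$. Here $P=M[\omega]\cong B[m]$, and $t$ is a cocycle of $\cG_2$ whose class in $H^1(\cG_2,B[\Z/m])$ is unramified.
\item[(ii)] $A=A_j''$, the quotient of $A_j$ by the classes of the odd ramified primes. Here $P=0$, and $t$ is as in (i) with $\epsilon_0t=0$.
\item[(iii)] $A=A_j'$. Here $P=0$, and $t$ agrees on $\cG_2$ with some $s_b$.
\end{enumerate}
These sets $\cT$ are stable under translation by the $s_b|_0$. Products of such counts are handled by direct sums.

In these cases \eqref{eq:main} depends only on the conjugacy class of $\varrho_n|_{\cG_2}$ under the powers of $x$. Indeed, conjugate by $x^a$ and multiply the three $2$-adic coordinates of $t$ by $x^a$. This respects $\cT$, each $M'$ and the forms $\widetilde B_v$. It changes $\Psi_2$ and $\Psi_{2'}$ by Hermitian forms over $\cD$, which do not affect $\Omega\Psi_0(t,t)$. By Kummer theory, \eqref{eq:main} thus depends only on $n$ modulo a power of $2$. So it has a mean value, and all mixed moments of the quantities
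\begin{equation}\label{eq:quant}
|\Hom(A_j,B)|/|B[2^j]|^r,\qquad |\Hom(A_j'',B)|,\qquad|\Hom(A_j',B)|
\end{equation}
converge. This remains true in any residue class modulo a power of $2$, as we may take $\cT$ empty outside the class.

Now take case (iii) with $n\not\equiv\pm1\bmod8$. For the nonzero $b\in\F^\pm$, the restriction of $s_b$ to $\cG_2$ is the character of $\Q_2(\sqrt{\pm n})$, which is nontrivial. So $b\mapsto s_b|_{\cG_2}$ is injective on every module, and $|\cT\cap M'^4|=|M'|\,|eM'|$. For $t$ in this set, Proposition~\ref{prop:herm} gives $\Omega\Psi_0(t,t)=\Omega\Phi(s_b,s_b)=0$. Hence \eqref{eq:main} equals $\sum_{M'}|\Alt(M')|/|(1-e)M'|$.
\end{proof}

\subsection{The distribution}
\begin{lem}\label{lem:unique}
Consider probability measures on the integer vectors $(d_0,\dots,d_s)$ with $d_0\geq0$ and $|d_i|\leq C(d_0+1)$, for which $d_0=t$ has probability $O(C^t2^{-t^2})$. Such a measure is determined by the means of $2^{\sum k_id_i}$ for integers $k_i\geq0$.
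\end{lem}

\begin{proof}
Take two such measures with the same moments, and fix $k_1,\dots,k_s$. Let $\nu(t)$ be the difference of the two integrals of $2^{\sum_{i\geq1}k_id_i}$ over the set $d_0=t$. The entire function $F(z)=\sum\nu(t)z^t$ satisfies $\log_2|F(z)|\leq a^2/4+O(a)$ on $|z|=2^a$, and it vanishes at $1,2,4,\dots$. If $F\neq0$, Jensen's formula gives $\max\log_2|F(z)|\geq a^2/2-O(a)$ on that circle. So $\nu=0$. For a given $d_0$ the other coordinates lie in a finite set, where moments determine the measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
Fix $a_0$. Form the vector of the base $2$ logarithms of \eqref{eq:quant}, for $j\leq j_0$ and $B=\Z/2^a$ with $a\leq a_0$. Take $d_0=\rk_2A_1'$, which is $r_4+O(1)$. The vector satisfies the inequalities of Lemma~\ref{lem:unique}, because $|P|^r\ll N_n\leq|P|^r|\Sel(M)|$. By the results of Fouvry and Kl\"uners, its laws are tight, and every subsequential limit has the required tail and the limiting moments. So the laws converge. This proves convergence for the $d_{j,a}$ with $a\leq a_0$, and for the groups $A_j'/2^{a_0}$.

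It remains to show that the upper density of the $n$ for which $A_j$ has exponent at least $2^a$ tends to $0$ with $a$. The kernel of $A_j\to A_j''$ is killed by $m=2^j$, so we may consider $A_j''$. We bound \eqref{eq:main} in case (ii) for $M=V_j/2^a$, with constants independent of $a$.

The representation $V_j\otimes\Q_2$ is a sum of $j$ distinct absolutely irreducible representations of $G$, on which $x$ has order $2,4,\dots,2^j$. So the image of $\Lambda$ has finite index in a product of $j$ matrix rings over $\Z_2$. Every stable lattice therefore has bounded index in a sum of multiples of $j$ fixed lattices, and $M$ has $O(a^j)$ submodules $M'$.

The element $[1+2m]$ acts trivially on $M'$, so $2m$ kills $\Alt(M')$. As $M'$ has bounded rank, $|\Alt(M')|\ll1$. The cocycles in $\cT$ factor through an extension of $\Z_2$ by a finite inertia group $\bar I$ of bounded order. At most $|M'|\,|H^1(\bar I,M')|\ll|M'|$ of them take values in $M'$. Hence $|\cT\cap M'^4|\ll|M'|^2$.

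So the mean value of $|\Hom(A_j'',\Z/2^a)|$ is $O(a^j)$. The $n$ for which $A_j''$ has exponent at least $2^a$ thus have upper density $O(a^j2^{-a})$. The last assertion of the theorem holds because $\ord_2(h_{K_j})-jr=\sum_ad_{j,a}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Let the coordinates of $b\in M^d$ generate the submodule $M'$. Then $(1-e)\xi b=0$ with probability $|(1-e)M'|^{-1}$. For $y\in(M'^*)^d$ put $u_i=(y_i,b_i)\in M'^*\oplus M'$. We have
\[\pair{y,(Y+Y^\dagger)b}=\sum_{i,j}\pair{u_i,Y_{ij}u_j}.\]
This vanishes for all $Y$ if and only if the $u_i$ generate an isotropic submodule. That submodule surjects onto $M'$, so it is the graph of an element of $\Alt(M')$. Hence $(Y+Y^\dagger)b=0$ with probability $|\Alt(M')|\,|M'|^{-d}$. As $d\to\infty$, almost all $b\in M'^d$ generate $M'$. So the mean of $|\cK(M)|$ tends to the sum in Theorem~\ref{thm:moments}.

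On $\F^+$ the matrix $Y+Y^\dagger$ acts as a uniform matrix over $\F_2$, and on $\F^-$ as its transpose. So Lemma~\ref{lem:unique} applies to the model, with $d_0=\dim\cK(\F^+)$. The two limits therefore agree modulo each $2^{a_0}$. We have just seen that no mass escapes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quartic}]
We compute in the model. We have $\mathsf A_1=0$ if and only if $\cK(\F^+)=0$. In the limit, $Y+Y^\dagger$ is invertible with probability $\eta$, and then $\mathsf A_2=0$. The only other possibility is that it has corank $1$ on $\F^+$ and that $\xi$ is nonzero on the kernel. This has limiting probability $2\eta\cdot\frac12=\eta$.

In the second case, change the basis so that $Y+Y^\dagger\equiv\mathrm{diag}(1,\dots,1,0)\bmod\fr$, and eliminate the first $d-1$ variables. The remaining equations are $(t+t^*)b=0$ and $(1-e)\xi'b=0$, where $t$ is Haar random in $\Z_2+\fr$ and independent of $\xi'$. The element $(1-e)\xi'+e$ is a unit. Rescaling $b$ by it, we get
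\[\cK(M)=\{b\in eM:(t+t^*)b=0\}.\]

We have $eV_2=\Z_2v$ with $v=x-x^{-1}$. The saturated submodule $V'=\Z_2v+\Z_2xv$ is a copy of $\Z_2[i]$, on which $\delta(\gamma)=0$ and $\delta(\gamma)^*=2(i-1)$. For $a=x,e,\delta(\gamma)$, the element $a^*$ acts on $V'/2$ as the adjugate of $a$. So this holds for all $a\in\widehat R$, and $t+t^*$ acts on $V'/2$ as the trace of $t$, which is $0$. Taking $t=1$ and $t=\delta(\gamma)$ shows that $t\mapsto(t+t^*)v$ maps onto $2V'$.

Thus $(t+t^*)v$ is Haar random in $2V'\cong2\Z_2^2$. The group $\mathsf A_2$ is cyclic, and its order is the largest power of $2$ dividing this vector. That order is $2^i$ with probability $3/4^i$ for $i\geq1$.
\end{proof}

\end{document}
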